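\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}

\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\kk}{\mathfrak{k}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Ricci Solitons as Limits of Einstein Manifolds]{Shrinking Ricci solitons as limits of compact Einstein manifolds}
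\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{smooth metric measure space, quasi-Einstein metric, shrinking Ricci soliton, Einstein manifold, dimension-free estimate}
\subjclass[2020]{Primary 53C25; Secondary 53E20}

\begin{abstract}
Let $M$ be a nondegenerate shrinking gradient Ricci soliton which is compact, or asymptotically conical, or four-dimensional with bounded scalar curvature. We show that $M$ is the limit of compact $m$-quasi-Einstein smooth metric measure spaces as $m\to\infty$. Thus $M$ determines a closed Einstein manifold in every sufficiently large dimension. The volumes of these manifolds, relative to the sphere, converge to the Gaussian density of $M$. No symmetry or complex structure is required of $M$. The proof rests on a perturbation theory for the Einstein equation whose constants do not depend on the dimension.
\end{abstract}
\maketitle

\section{Introduction}
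\label{sec:intro}

Quasi-Einstein metrics depend on a dimensional parameter $m$. When $m\geq2$ is an integer they are the bases of Einstein warped products with $m$-dimensional fibers, and when $m=\infty$ they are gradient Ricci solitons. In the explicit examples the two cases are joined by a limit. The round hemisphere, with a suitable measure, converges to the Gaussian soliton on $\bR^n$, and the closed examples of L\"u, Page and Pope~\cite{LPP} converge to the Koiso--Cao soliton.

Case~\cite{Case} asked how typical such families are. He proved a precompactness theorem, uniform in $m$, which shows that closed quasi-Einstein manifolds with $m\to\infty$ subconverge to shrinking solitons under bounds on an energy and on the curvature. This leaves the opposite direction open: given a shrinking soliton, is there a family converging to it? The question is most delicate for noncompact solitons. These include the models of local singularities of the Ricci flow, and for them one has to produce a \emph{closed} Einstein manifold out of a noncompact space.

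The earlier results in this direction that we know of use an ansatz or K\"ahler geometry. The constructions of L\"u, Page and Pope~\cite{LPP} and of Hall~\cite{Hall} reduce to ordinary differential equations. Batat, Hall and Murphy~\cite{BHM} study the stability of families converging to a soliton, taking the family as given. Apostolov, Lahdili and Legendre~\cite{ALL} obtain Sasaki--Einstein manifolds of large dimension from any compact K\"ahler--Ricci soliton.

The purpose of this article is to give a general converse to Case's theorem. Let $(M^n,g,f)$ be a shrinking soliton with bounded curvature, and suppose that it has no infinitesimal deformations which are invariant under its isometry group. We also impose an upper bound on the curvature at infinity, which is automatic if $M$ is compact, asymptotically conical, or four-dimensional. We prove that for all large $m$ the closed manifold
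\[ \left\{ (x,y)\in M\times\bR^{m+1} \colon 2f(x)+|y|^2=m+n-1 \right\} \]
carries an $\mathrm{O}(m+1)$-invariant Einstein metric, and that the orbit spaces converge to $M$. The precise statement is Theorem~\ref{thm:main}. Apart from the products in Corollary~\ref{cor:products}, we do not treat degenerate solitons.

Three difficulties have to be overcome. The first is to find an approximate solution which is accurate on the whole manifold, whose diameter is of order $\sqrt m$ when $M$ is noncompact. The induced metric on the hypersurface above is not accurate enough. We correct it by running the Ricci flow of $M$ for a time that depends linearly on $f$, after which the leading error cancels identically. This is in the spirit of Perelman's almost Ricci-flat manifold of large dimension~\cite[\S6]{Perelman}.

The second is to solve a quasilinear elliptic equation with estimates that are uniform as the dimension tends to infinity. The curvature of our approximate solution is bounded in the Hilbert--Schmidt norm, and the nonlinear terms of the Ricci--DeTurck operator contain no traces. We can therefore use the semigroup approach to Schauder theory of Cannarsa and Da Prato~\cite{CDP} and Lunardi~\cite{Lunardi}, which is insensitive to the dimension.

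The third is that the limiting linear operator always has a kernel, because $f$ differs from an eigenfunction by a constant. We remove this kernel by terms of finite rank, chosen so that the Bianchi identity forces them to vanish at a solution.

The article is arranged as follows.

In Section~\ref{sec:review} we recall the facts we need about quasi-Einstein metrics and solitons.

In Section~\ref{sec:dimfree} we prove the estimates which are independent of the dimension.

In Section~\ref{sec:approx} we construct the approximate Einstein metrics.

In Section~\ref{sec:main} we state the main theorem, comment on its hypotheses, and prove it. Some computations are collected in the appendix.

\section{A Review of Quasi-Einstein Metrics and Shrinkers}
\label{sec:review}

\subsection{Quasi-Einstein Metrics}

A smooth metric measure space (SMMS) $(B^n,g,v^m\dvol)$ is \emph{quasi-Einstein}, with quasi-Einstein constant $\lambda$ and characteristic constant $\mu$, if
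\begin{equation}
\label{eqn:qe}
\Ric-mv^{-1}\nabla^2v=\lambda g,\qquad v\Delta v+(m-1)|\nabla v|^2+\lambda v^2=\mu .
\end{equation}
For an integer $m\geq2$, these equations say that $g+v^2g_F$ is Einstein with constant $\lambda$ whenever $(F^m,g_F)$ is Einstein with constant $\mu$. As in~\cite{HPW}, we allow $B$ to have a boundary on which $v$ vanishes. The fiber is then a round sphere, and it collapses smoothly over $\partial B$.

\subsection{Shrinkers}

A \emph{shrinker} is a complete connected Riemannian manifold $(M^n,g)$ with a function $f$ such that
\begin{equation}
\label{eqn:shrinker}
\Ric+\nabla^2f=g,\qquad R+|\nabla f|^2=2f .
\end{equation}
One has $R\geq0$. The function $f$ is proper and grows quadratically, and the volume grows polynomially~\cite{CaoZhou,Chen}. The \emph{Gaussian density} is
\[ \Theta=(2\pi)^{-n/2}\int_Me^{-f}\dvol . \]
We assume throughout that the curvature of $M$ is bounded. By Shi's estimates~\cite{Shi}, so are all its derivatives.

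Our sign convention is $\Ric_{ij}=R_{ikjk}$, and we put $\Ro(h)_{ij}=R_{ikjl}h_{kl}$. Let $K(x)$ be the largest eigenvalue of $\Ro$ on symmetric two-tensors at $x$, and set
\[ K_\infty=\limsup_{x\to\infty}K(x), \]
with $K_\infty=-\infty$ if $M$ is compact.

Write $\Delta_f=\Delta-\nabla_{\nabla f}$, $\dv_f=e^f\dv e^{-f}$, $L=\Delta_f+2\Ro$ and $\psi=f-\frac n2$. We use the following standard identities (see~\cite{CaoZhu,CM}):
\begin{gather}
\label{eqn:ids1}
\Delta_f\psi=-2\psi,\qquad L\Ric=2\Ric,\qquad \dv_f\Ric=0,\qquad 2\Ric(\nabla f)=\nabla R,\\
\label{eqn:ids2}
\Delta_f\nabla u=\nabla(\Delta_f+1)u,\qquad \dv_f\Delta_fZ=(\Delta_f+1)\dv_fZ,\\
\label{eqn:ids3}
L\nabla^2u=\nabla^2(\Delta_f+2)u,\qquad \dv_fLh=(\Delta_f+1)\dv_fh,\\
\label{eqn:ids4}
\dv_f\Lie_Zg=(\Delta_f+1)Z+\nabla\dv_fZ .
\end{gather}

The space $L^2$ and its inner product $(\cdot,\cdot)$ always refer to the measure $e^{-f}\dvol$. Integration by parts gives
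\[ \bigl\||\nabla f|\,T\bigr\|_{L^2}^2\leq4\|\nabla T\|_{L^2}^2+2n\|T\|_{L^2}^2 \]
for any tensor $T$. It follows that $\Delta_f$, which is essentially self-adjoint, has compact resolvent on each tensor bundle, and so does $L$. Their eigentensors have all derivatives in $L^2$, which justifies the integrations by parts below. Every tensor of polynomial growth lies in $L^2$.

\subsection{Nondegeneracy}

Let $G$ be the group of isometries of $M$ which preserve $f$. It is compact, since $f$ is proper.

\begin{defn}
A shrinker is \emph{nondegenerate} if zero is the only $G$-invariant symmetric two-tensor $h\in L^2$ with $Lh=0$ and $\dv_fh=0$.
\end{defn}

In other words, there are no invariant infinitesimal solitonic deformations in the sense of~\cite{Kroencke}. From now on all tensors on $M$ are taken to be $G$-invariant. Let $\mH$ be the kernel of $\Delta_f+2$ on functions in $L^2$. Let $\kk$ be the space of vector fields $Y\in L^2$ with $(\Delta_f+1)Y=0$ and $\dv_fY=0$.

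\begin{lem}
\label{lem:kernels}
The elements of $\kk$ generate subgroups of $G$, and the kernel of $\Delta_f+1$ on vector fields is the orthogonal sum $\kk\oplus\nabla\mH$. If $M$ is nondegenerate, then $\ker L=\nabla^2\mH$.
\end{lem}

\begin{proof}
If $Y\in\kk$, then $\dv_f\Lie_Yg=0$ by~\eqref{eqn:ids4}. Pairing with $Y$ shows that $Y$ is a Killing field. Then $\dv_fY=0$ gives $Yf=0$.

By~\eqref{eqn:ids2}, $\nabla\mH\subset\ker(\Delta_f+1)$. Conversely, if $(\Delta_f+1)Z=0$, then $u=\dv_fZ$ lies in $\mH$, and $Z+\frac12\nabla u\in\kk$.

By~\eqref{eqn:ids3}, $\nabla^2\mH\subset\ker L$. Conversely, if $Lh=0$, then $\dv_fh$ lies in $\ker(\Delta_f+1)$ and is orthogonal to the Killing fields in $\kk$. Hence $\dv_fh=\nabla u$ with $u\in\mH$. Since $\dv_f\nabla^2u=-\nabla u$ by~\eqref{eqn:ids4}, the tensor $h+\nabla^2u$ is a divergence-free element of $\ker L$, and so it vanishes.
\end{proof}

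\section{Estimates Independent of the Dimension}
\label{sec:dimfree}

In this section $(X^N,\gamma)$ is a closed manifold, $E=\Ric-\gamma$, and
\begin{equation}
\label{eqn:bdd}
|\nabla^j\Rm|+|\nabla^jE|\leq\Lambda,\qquad 0\leq j\leq3 .
\end{equation}
Constants may depend on $\Lambda$ and on the ranks of the tensors involved, but not on $N$.

All pointwise norms are Hilbert--Schmidt norms. Thus $|\gamma|=\sqrt N$, and taking a trace can cost a factor $\sqrt N$. We reserve the notation $S\ast T$ for a universal linear combination of contractions in which \emph{no two indices of the same factor are contracted with each other}, and likewise for more factors. By the Cauchy--Schwarz inequality, $|S\ast T|\leq C|S||T|$.

\subsection{Schauder Estimates}

Put $\|T\|_k=\sum_{j\leq k}\sup|\nabla^jT|$ for integers $k\geq0$, and
\[ \|T\|_{1/2}=\sup_{0<r\leq1}r^{-1/2}\inf\left\{\|T_0\|_0+r\|T_1\|_1\colon T=T_0+T_1\right\} . \]
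For a fixed $X$ this is equivalent to the usual norm of $C^{0,1/2}$. We have $\|T\|_0\leq\|T\|_{1/2}\leq\|T\|_1$. Writing $S\ast T=(S_0\ast T+S_1\ast T_0)+S_1\ast T_1$ and using $\|T_1\|_0\leq\|T\|_0+\|T_0\|_0$, we also see that
\begin{equation}
\label{eqn:algebra}
\|S\ast T\|_{1/2}\leq C\|S\|_{1/2}\|T\|_{1/2} .
\end{equation}

\begin{prop}
\label{prop:schauder}
For every tensor $T\in C^{2,1/2}$ and every $0<\tau\leq1$,
\begin{align}
\label{eqn:interp} \|T\|_2&\leq C\tau^{1/4}\|\Delta T\|_{1/2}+C\tau^{-1}\|T\|_0,\\
\label{eqn:schauder} \|\nabla^2T\|_{1/2}&\leq C\|\Delta T\|_{1/2}+C\|T\|_0 .
\end{align}
\end{prop}

\begin{proof}
The second Bianchi identity expresses the divergence of $\Rm$ in terms of $\nabla E$. The Ricci identity therefore takes the form
\[ \Delta\nabla T-\nabla\Delta T=\nabla T+E\ast\nabla T+\Rm\ast\nabla T+\nabla E\ast T . \]
By iteration, $|\Delta\nabla^jT-\nabla^j\Delta T|\leq C\sum_{l\leq j}|\nabla^lT|$ for $j\leq3$. So if $T(\tau)$ solves the heat equation, then
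\[ (\partial_\tau-\Delta)|\nabla^jT|^2\leq-2|\nabla^{j+1}T|^2+C\sum_{l\leq j}|\nabla^lT|^2 . \]
For $i\in\{0,1\}$ and $\tau\leq1$, the function
\[ \Phi=\sum_{l\leq i}|\nabla^lT|^2+\sum_{l=i+1}^3\frac{\tau^{l-i}}{(l-i)!}|\nabla^lT|^2 \]
then satisfies $(\partial_\tau-\Delta)\Phi\leq C\Phi$. The maximum principle gives
\[ \|e^{\tau\Delta}S\|_j\leq C\tau^{(i-j)/2}\|S\|_i,\qquad i\leq j\leq3 . \]
Decomposing $S$ as in the definition of $\|S\|_{1/2}$ with $r=\sqrt\tau$, we deduce that
\begin{equation}
\label{eqn:smoothing}
\|e^{\tau\Delta}S\|_j\leq C\tau^{1/4-j/2}\|S\|_{1/2},\qquad j=1,2,3 .
\end{equation}

Now $T=e^{\tau\Delta}T-\int_0^\tau e^{s\Delta}\Delta T\,ds$, and~\eqref{eqn:interp} follows from~\eqref{eqn:smoothing} with $j=2$. For~\eqref{eqn:schauder}, take $\tau=1$ and write $\nabla^2T=T_0+T_1$, where $T_0$ is the contribution of $0\leq s\leq r^2$. By~\eqref{eqn:smoothing},
\[ \|T_0\|_0\leq Cr^{1/2}\|\Delta T\|_{1/2},\qquad \|T_1\|_1\leq Cr^{-1/2}\|\Delta T\|_{1/2}+C\|T\|_0 . \qedhere \]
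\end{proof}

\subsection{The Ricci--DeTurck Operator}

Given a metric $\tilde g=\gamma+h$, write $\tilde g^{-1}=\gamma^{-1}-\hat h$, so that $\hat h=h-h^2+\dotsb$ when $h$ is small. The DeTurck vector field is
\begin{equation}
\label{eqn:W}
W^k=\tilde g^{ab}(\tilde\Gamma_{ab}^k-\Gamma_{ab}^k)=\tilde g^{kl}\tilde g^{ab}\left(\nabla_ah_{bl}-\tfrac12\nabla_lh_{ab}\right) .
\end{equation}
Put $L_\gamma=\Delta+2\Ro$, computed with respect to $\gamma$.

\begin{lem}
\label{lem:deturck}
We have
\[ -2\Ric(\tilde g)+2\tilde g+\Lie_W\tilde g=-2E+L_\gamma h+Q(h), \]
where $Q(h)$ is a sum of terms of the types
\[ E\ast h,\qquad \hat h\ast\nabla^2h,\qquad \Rm\ast h\ast\hat h,\qquad \nabla h\ast\nabla h, \]
the last with up to two additional factors of $\hat h$.
\end{lem}

\begin{proof}
By~\cite[Lemma~2.1]{Shi},
\[ -2\Ric(\tilde g)+\Lie_W\tilde g=\tilde g^{ab}\nabla_a\nabla_bh-\tilde g\circ\bigl(\Ric-\Ro(\hat h)\bigr)-\bigl(\Ric-\Ro(\hat h)\bigr)\circ\tilde g+q, \]
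where $\circ$ is composition with respect to $\gamma$ and
\begin{align*}
q_{ij}=\tfrac12\tilde g^{ab}\tilde g^{cd}\bigl(&\nabla_ih_{ca}\nabla_jh_{db}+2\nabla_ah_{jc}\nabla_dh_{ib}-2\nabla_ah_{jc}\nabla_bh_{id}\\
&-2\nabla_jh_{ca}\nabla_bh_{id}-2\nabla_ih_{ca}\nabla_bh_{jd}\bigr) .
\end{align*}
Every contraction in $q$ joins the two different factors of $\nabla h$. Now substitute $\Ric=\gamma+E$ and $\hat h=h-h\circ\hat h$.
\end{proof}

\section{An Almost Einstein Hypersurface}
\label{sec:approx}

Let $(M^n,g,f)$ be a shrinker with bounded curvature and let $m$ be a large integer. Put
\[ N=m+n,\qquad \eps=\frac1m,\qquad \omega=1+f,\qquad V=\nabla f . \]
Constants may depend on $M$, but not on $m$. For $a=\eps^p\omega^q$, we write $T=O(a)$ if $|\nabla^kT|\leq C_ka$ for \emph{every} $k\geq0$. For example, $V=O(\omega^{1/2})$ and $\nabla^2f=O(1)$.

\subsection{Shifting Time}

Let $\varphi_s$ be the flow of $(1-2s)^{-1}V$ with $\varphi_0$ the identity. Set
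\[ g_s=(1-2s)\varphi_s^\ast g,\qquad f_s=(1-2s)f\circ\varphi_s,\qquad s<\tfrac12 . \]
Then $g_s$ is a Ricci flow. Since $\varphi_s$ preserves $V$, it follows from~\eqref{eqn:shrinker} that
\begin{equation}
\label{eqn:flow}
\begin{aligned}
g_s(V,\cdot)&=df_s, & \tfrac12\Lie_Vg_s&=g_s-(1-2s)\Ric_s,\\
\partial_sf_s&=-(1-2s)R_s, & g_s(V,V)&=2f_s-(1-2s)^2R_s .
\end{aligned}
\end{equation}

We say that a family of tensors $T_s$, $|s|\leq\frac13$, independent of $m$, has \emph{order $q$} if $\partial_s^jT_s=O(\omega^q)$ uniformly in $s$ for each $j\geq0$. By Shi's estimates, $g_s$, $g_s^{-1}$ and $\Rm_s$ have order zero.

Define the function
\[ t=\frac{\eps}{2}\left(f-\frac n2\right) \]
on $M$, and let $M_m=\{t<\frac13\}$. On this set $\eps\omega\leq C$ and $dt=O(\eps\omega^{1/2})$. We write $T_t$ for the tensor whose value at $x$ is $T_{t(x)}(x)$. If $T_s$ has order $q$, then
\begin{equation}
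\label{eqn:taylor}
T_t=O(\omega^q),\qquad T_t=T_0+O(\eps\omega^{q+1}) .
\end{equation}

Now put $\bar g=g_t$ and $\bar f=f_t$ on $M_m$. Note that $\bar f=f+O(\eps\omega)$, and that the meaning of $O(a)$ is the same for $g$ and for $\bar g$. Using bars for quantities computed from $\bar g$, set
\begin{align*}
P&=\bar g-\bar\nabla^2\bar f, & \sigma&=\bar\Delta\bar f-|\bar\nabla\bar f|^2+2\bar f-n,\\
S&=\overline{\Ric}-P, & \mK&=\overline{\Rm}(\bar\nabla\bar f,\cdot,\bar\nabla\bar f,\cdot) .
\end{align*}
Finally, let $\mK_s=\Rm_s(V,\cdot,V,\cdot)$.

\begin{lem}
\label{lem:ambient}
On $M_m$ the following hold.
\begin{enumerate}
\item $\overline{\Rm}=\Rm_t+O(\eps\omega^{1/2})$ and $\bar\nabla\bar f=V+O(\eps\omega^{1/2})$.
\item $\mK_0=O(\omega^{1/2})$ and $\mK=\mK_0+O(\eps\omega^{3/2})$.
\item $S=\eps(\mK_0-\Ric+\Ric^2)+O(\eps^2\omega^{3/2})$.
\item $P=\Ric+O(\eps\omega)$, $\;|\bar\nabla\bar f|^2-2\bar f=-R+O(\eps\omega)$, and $\sigma=O(\eps\omega)$.
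\end{enumerate}
\end{lem}

\begin{proof}
(1) At a point $x$, the two-jets of $\bar g$ and of $g_{t(x)}$ differ by terms linear in $dt$ and $\nabla^2t$ and a term quadratic in $dt$. Hence
\begin{equation}
\label{eqn:rmbar}
\overline{\Rm}=\Rm_t+\eps B_t+O(\eps^2\omega)
\end{equation}
for a family $B_s$ of order $\frac12$. By~\eqref{eqn:flow}, $d\bar f=\bar g(V,\cdot)-(1-2t)R_t\,dt$. Thus $\bar\nabla\bar f=V+\eps U_t$, where $U_s=-\frac12(1-2s)R_s\,g_s^{-1}df$ has order $\frac12$.

(2) By~\eqref{eqn:flow}, the $g_s$-Hessian of $f_s$ is $g_s-(1-2s)\Ric_s$. The Ricci identity then expresses $\Rm_s(V,\cdot,\cdot,\cdot)$ in terms of the derivative of $\Ric_s$, so this family has order zero. Hence $\mK_s$ has order $\frac12$. By (1), $\mK=\mK_t+O(\eps\omega^{3/2})$, and~\eqref{eqn:taylor} applies.

(3) We have $V(t)=\frac\eps2(2f-R)$, so $V(t)-2t=\frac\eps2(n-R)$ is of size $\eps$. By~\eqref{eqn:flow},
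\[ \tfrac12\Lie_V\bar g=\bar g-\bigl(1-2t+V(t)\bigr)\Ric_t=\bar g-\Ric_t-\tfrac\eps2(n-R)\Ric_t . \]
Therefore
\[ S=(\overline{\Ric}-\Ric_t)-\tfrac\eps2(n-R)\Ric_t+\tfrac\eps2\Lie_{U_t}\bar g . \]
By~\eqref{eqn:rmbar}, this equals $\eps D_t+O(\eps^2\omega)$ for a family $D_s$ of order $\frac12$. So $S=\eps D_0+O(\eps^2\omega^{3/2})$ by~\eqref{eqn:taylor}. The expansion holds for all small real $\eps>0$, and hence $D_0$ is the derivative of $S$ at $\eps=0$. This derivative is computed in Lemma~\ref{lem:first_order}.

(4) The first claim follows from (1) and (3). The second follows from (1) and the last identity in~\eqref{eqn:flow}. Together they give the third.
\end{proof}

\subsection{The Hypersurface and Its Curvature}

Give $M_m\times\bR^{m+1}$ the metric $\bar\gamma=\bar g+|dy|^2$, and let $F=\bar f+\frac12|y|^2$.

\begin{defn}
We let $X_m=\{2F=N-1\}\subset M_m\times\bR^{m+1}$, and denote its induced metric by $\gamma$.
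\end{defn}

Since $|\bar f-f|\leq C$, we have $t\leq\frac14+C\eps$ on $X_m$, and so $X_m$ is compact. Along $X_m$, the length $\rho$ of the gradient of $F$ is the restriction of a function on $M_m$:
\[ \rho^2=N-1+|\bar\nabla\bar f|^2-2\bar f=m+O(1) . \]
Hence $X_m$ is a smooth closed $N$-manifold, and $G\times\mathrm{O}(m+1)$ acts on it by isometries.

If $M$ is compact, then $X_m\cong M\times S^m$. In general $V\bar f=2\bar f+O(1)$, so $\{2\bar f\leq N-1\}$ is diffeomorphic to any large sublevel set $M_0$ of $f$. Thus $X_m$ is the boundary of $M_0\times D^{m+1}$, with its corners rounded. In particular, it is diffeomorphic to the hypersurface in the introduction.

Let $\nu$ be the outward unit normal of $X_m$. We regard covariant tensors on $M_m$ as tensors on the product and, by restriction, on $X_m$. The ambient Hessian of $F$ is $\bar\gamma-P$, so the second fundamental form is
\begin{equation}
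\label{eqn:A}
A=\rho^{-1}(\gamma-P) .
\end{equation}

\begin{lem}
\label{lem:restrict}
On $X_m$ we have $A=O(1)$ and $\Rm=O(1)$. If $T=O(a)$ on $M_m$, then its restriction satisfies $T=O(a)$ on $X_m$.
\end{lem}

\begin{proof}
The derivative of the restriction of $T$ is the restriction of $\bar\nabla T$, plus tensor products of $A$ with the tensors obtained by inserting $\nu$ into one slot of $T$. Inserting $\nu$ is the same as inserting $\rho^{-1}\bar\nabla\bar f=O(1)$. So each of these tensors is again the restriction of a tensor on $M_m$ which is $O(a)$.

In~\eqref{eqn:A}, the tensor $\gamma$ is parallel of norm $\sqrt N$, while $\rho^{-1}$ and $\rho^{-1}P$ are $O(\eps^{1/2})$ on $M_m$. The bounds for $\nabla^kA$ and $\nabla^kT$ thus follow together by induction on $k$. The Gauss equation then bounds $\Rm$.
\end{proof}

\begin{prop}
\label{prop:error}
The tensor $E=\Ric(\gamma)-\gamma$ satisfies $E=O(\eps^{3/2}\omega)$. In particular $E=O(m^{-1/2})$, and~\eqref{eqn:bdd} holds with $\Lambda$ independent of $m$.
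\end{prop}

\begin{proof}
The ambient Laplacian of $F$ is $\bar\Delta\bar f+m+1$, which equals $\rho^2+2+\sigma$ along $X_m$. With $p=\sigma+P(\nu,\nu)$, this gives
\begin{equation}
\label{eqn:mean}
\tr A=\rho+\rho^{-1}(1+p) .
\end{equation}
The Gauss equation reads $\Ric(\gamma)=P+S-\rho^{-2}\mK+(\tr A)A-A^2$. The square of the restriction of $P$ is the restriction of $P^2$ minus $P(\nu)\otimes P(\nu)$. Substituting~\eqref{eqn:A} and~\eqref{eqn:mean}, we obtain
\[ E=S+\rho^{-2}\left(P-P^2-\mK\right)+\rho^{-2}\bigl(p(\gamma-P)+P(\nu)\otimes P(\nu)\bigr) . \]

Since $\rho^{-2}=\eps+O(\eps^2)$, Lemma~\ref{lem:ambient} shows that the terms of order $\eps$ in the first two summands cancel. Their sum is $O(\eps^2\omega^{3/2})$, and hence $O(\eps^{3/2}\omega)$. Next, $\rho^{-1}\bar\nabla\bar f=O(\eps^{1/2}\omega^{1/2})$, so both $p$ and $P(\nu)\otimes P(\nu)$ are $O(\eps\omega)$. As $|\gamma|=\sqrt N$, the last summand is also $O(\eps^{3/2}\omega)$.
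\end{proof}

\subsection{A Barrier}

Assume now that $K_\infty<\frac32$. Fix a number $\kappa$ with $\max\{1,K_\infty\}<\kappa<\frac32$, and set
\[ w=\left(\frac{\omega}{1-2t}\right)^{\kappa} . \]
This function is uniformly comparable to $\omega^\kappa$, and so $w\leq Cm^\kappa$.

\begin{lem}
\label{lem:barrier}
On $X_m$,
\begin{equation}
\label{eqn:barrier}
d\log w=O(\omega^{-1/2}),\qquad \frac{\Delta w}{w}=-\frac{2\kappa}{1-2t}+O(\omega^{-1/2}) .
\end{equation}
Moreover, there are $\delta,r_0>0$ such that, for all large $m$ and every symmetric two-tensor $h$ at a point of $X_m$ where $f\geq r_0$,
\begin{equation}
\label{eqn:barrier2}
\frac{\Delta w}{w}|h|^2+2\lp\Ro(h),h\rp\leq-\delta|h|^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $u=\kappa^{-1}\log w$. Then $du=\bigl(\omega^{-1}+\eps(1-2t)^{-1}\bigr)df=O(\omega^{-1/2})$, and
\[ du(V)=(2f-R)\left(\frac1\omega+\frac{\eps}{1-2t}\right)=\frac{2}{1-2t}+O(\omega^{-1}) . \]
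The Laplacian of $u$ on $X_m$ is $\bar\Delta u-\bar\nabla^2u(\nu,\nu)-(\tr A)\,du(\nu)$. By~\eqref{eqn:mean} and Lemma~\ref{lem:ambient}, it equals $-du(V)+O(\omega^{-1/2})$. This proves~\eqref{eqn:barrier}.

Extend $h$ by zero on $\nu$, and let $h'$ and $h''$ be its diagonal blocks on $TM$ and $\bR^{m+1}$. By the Gauss equation,
\[ \lp\Ro(h),h\rp=\bar R_{ikjl}h'_{ij}h'_{kl}+\lp A,h\rp^2-\tr(AhAh) . \]
By Lemma~\ref{lem:ambient}(1), the first term is at most
\[ \left(\frac{K(\varphi_t(x))}{1-2t}+Cm^{-1/2}\right)|h'|^2 . \]
By~\eqref{eqn:A}, we have $|\lp A,h\rp|\leq|h''|+Cm^{-1/2}|h|$, and the last term is at most $C\eps|h|^2$.

Fix $\kappa_0$ with $\max\{1,K_\infty\}<\kappa_0<\kappa$. Since $f(\varphi_t(x))=\bar f(x)/(1-2t)$, the point $\varphi_t(x)$ tends to infinity with $x$, uniformly in $m$. Also $|h'|^2+|h''|^2\leq|h|^2$, and $t\geq0$ where $f\geq\frac n2$. Hence $\lp\Ro(h),h\rp\leq\kappa_0(1-2t)^{-1}|h|^2$ when $f$ and $m$ are large, and~\eqref{eqn:barrier2} follows.
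\end{proof}

\section{An Existence Theorem}
\label{sec:main}

We can now state our main result. The projection to $M$ identifies any given compact subset of $M$ with a subset of $B_m=X_m/\mathrm{O}(m+1)$ once $m$ is large.

\begin{thm}
\label{thm:main}
Let $(M^n,g,f)$ be a nondegenerate shrinker with bounded curvature and $K_\infty<\frac32$. For every sufficiently large integer $m$, the closed manifold $X_m$ admits a $G\times\mathrm{O}(m+1)$-invariant metric $\tilde g_m$ with $\Ric(\tilde g_m)=\tilde g_m$. These metrics have the following properties.
\begin{enumerate}
\item They are warped products $\tilde g_m=g^{(m)}+(m+n-1)v_m^2\,g_{S^m}$. The compact SMMS $(B_m,g^{(m)},v_m^m\dvol)$ is quasi-Einstein with $\lambda=1$ and $\mu=\frac{m-1}{m+n-1}$. It has a boundary if and only if $M$ is noncompact.
\item On each compact subset of $M$, the differences $g^{(m)}-g$ and $v_m^m-e^{-f}$ are bounded in $C^2$ by a constant times $1/m$. These SMMS converge to $(M,g,e^{-f}\dvol)$ in the smooth pointed Cheeger--Gromov sense.
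\item If $S^{m+n}$ is the round sphere with Einstein constant one, then
\[ \lim_{m\to\infty}\frac{\Vol(X_m,\tilde g_m)}{\Vol(S^{m+n})}=\Theta . \]
\end{enumerate}
\end{thm}

We make several comments before turning to the proof.

1) The curvature hypotheses hold if $M$ is compact. They also hold if the curvature tends to zero at infinity, as it does for asymptotically conical shrinkers. When $n=4$, they hold as soon as the scalar curvature is bounded; see Proposition~\ref{prop:four}.

2) For the Gaussian soliton we have $E=0$, and the theorem returns the positive elliptic Gaussians of~\cite{Case}, with the same constants $\lambda$ and $\mu$. In general, $(B_m,g^{(m)},v_m^m\dvol)$ is the analogue of this hemisphere with $M$ in place of $\bR^n$.

3) Nondegeneracy allows unstable directions, and it concerns only invariant tensors. It holds in particular for every shrinker whose only nonnegative modes come from scaling and diffeomorphisms. Naff and Ozuch~\cite{NO} showed that the four-dimensional Feldman--Ilmanen--Knopf soliton has this property (see also~\cite[\S2]{KO}). For that soliton $X_m$ is an $S^{m+2}$-bundle over $S^2$, and explicit Einstein metrics on such bundles appear in~\cite{LPP}. We do not verify nondegeneracy for any further soliton here. For instance, it is the only hypothesis left to check for the non-explicit soliton of Bamler, Cifarelli, Conlon and Deruelle~\cite{BCCD}.

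4) When $M$ is compact, one can treat $1/m$ as a regular perturbation parameter in~\eqref{eqn:qe}. The substance of the theorem is the noncompact case, where $B_m$ closes up at distance of order $\sqrt m$ and the equation degenerates along $\partial B_m$.

5) The proof describes the Einstein metric everywhere: $|\tilde g_m-\gamma|\leq Cm^{-3/2}\omega^\kappa$, which tends to zero uniformly. Near $\partial B_m$ we have $t\approx\frac14$. So the geometry there is that of the Ricci flow of $M$ halfway to its singular time.

6) Nondegeneracy is sufficient but not necessary, as Corollary~\ref{cor:products} shows. Without it, and without any condition on $K_\infty$, Proposition~\ref{prop:error} still gives closed manifolds with $|\Ric-\gamma|\leq Cm^{-1/2}$ whose orbit spaces converge to $M$. We do not know whether every shrinker is a limit of exact solutions.

\subsection{The Modified Equation}

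Let $u_1,\dotsc,u_d$ be an orthonormal basis of $\mH$. Given compactly supported invariant functions $\zeta_1,\dotsc,\zeta_d$, define
\[ \alpha(H)=\sum_i(H,\nabla^2\zeta_i)\,\zeta_i,\qquad b(Z)=\sum_i(Z,\nabla\zeta_i)\,\zeta_i \]
for symmetric two-tensors $H$ and vector fields $Z$ on $M$. Consider the operators
\begin{align*}
\mA'H&=LH+2\nabla^2\alpha(H),\\
\mA''\chi&=(\Delta_f+2)\chi+\sum_i(\chi,\Delta_f\zeta_i)\,\zeta_i,\\
\mB Z&=(\Delta_f+1)Z-\nabla b(Z),
\end{align*}
where $\chi$ is a function.

\begin{lem}
\label{lem:zeta}
The $\zeta_i$ can be chosen so that, on invariant tensors in $L^2$, the operators $\mA'$ and $\mA''$ are injective and $\ker\mB=\kk$.
\end{lem}

\begin{proof}
Suppose first that we take $\zeta_i=u_i$. By Lemma~\ref{lem:kernels}, $\mA'$ and $\mA''$ then have bounded inverses, and $\mB$ has a bounded inverse on $\kk^\perp$.

Now take $\zeta_i=\theta(f/r)u_i$, where $\theta$ is a cutoff function equal to one near zero. As $r\to\infty$, the tensors $\zeta_i$, $\nabla\zeta_i$, $\nabla^2\zeta_i$ and $\Delta_f\zeta_i$ converge in $L^2$ to their counterparts for $u_i$. So the finite rank terms converge in operator norm. Since gradients are orthogonal to $\kk$, the operator $\mB$ always vanishes on $\kk$ and preserves $\kk^\perp$. Any large $r$ will therefore do.
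\end{proof}

Fix such functions. Let $\Omega=\{f\leq r_0\}$, where $r_0$ is as in Lemma~\ref{lem:barrier} and is so large that the $\zeta_i$ are supported in the interior of $\Omega$. If $M$ is compact, take $\Omega=M$. We use the same letter for the preimage of $\Omega$ in $X_m$.

From now on, tensors on $X_m$ are assumed to be invariant under $G\times\mathrm{O}(m+1)$. Over any fixed compact subset of $M$ we can write
\[ \gamma=g^B+v^2g_{S^m},\qquad v^2=N-1-2\bar f,\qquad g^B=\bar g+dv^2 . \]
With $\eta=d\log v$, we have there, in every $C^k$ norm,
\begin{equation}
\label{eqn:local}
g^B=g+O(\eps),\qquad m\eta=-df+O(\eps) .
\end{equation}
An invariant vector field is the horizontal lift of a vector field on $M$. An invariant symmetric two-tensor has the form
\[ h=H+m^{-1/2}\chi\,v^2g_{S^m} \]
for a tensor $H$ and a function $\chi$ on $M$. The normalization is such that $|h|^2=|H|^2+\chi^2$. The horizontal leaves are totally geodesic and the splitting is parallel along them, so $|\nabla^jH|^2+|\nabla^j\chi|^2\leq|\nabla^jh|^2$.

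For $\tilde g=\gamma+h$, let $W$ be as in~\eqref{eqn:W}, and put
\[ Z=W+\tilde\nabla\alpha(H),\qquad \beta=\frac{b(Z)}{N-2} . \]
We will solve the equation
\begin{equation}
\label{eqn:modified}
-2\Ric(\tilde g)+2\tilde g+\Lie_Z\tilde g+2\beta\tilde g=0 .
\end{equation}
By Lemma~\ref{lem:deturck}, its left side equals $-2E+\mA h+\mathcal{Q}(h)$. Here
\begin{gather*}
\mA h=L_\gamma h+2\nabla^2\alpha(H)+2\beta_0\gamma,\qquad \beta_0=\frac{b(Z_0)}{N-2},\\
Z_0=\dv h-\tfrac12\nabla\tr h+\nabla\alpha(H),
\end{gather*}
with all derivatives taken with respect to $\gamma$, and
\begin{equation}
\label{eqn:Q}
\mathcal{Q}(h)=Q(h)+2(\tilde\nabla^2-\nabla^2)\alpha(H)+2(\beta-\beta_0)\gamma+2\beta h .
\end{equation}

\subsection{The Linear Estimate}

Let $\mX$ and $\mY$ be the spaces of invariant symmetric two-tensors of class $C^{2,1/2}$ and $C^{0,1/2}$ on $X_m$. Writing $T=h/w$, we give them the norms
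\[ \|h\|_\mX=\|T\|_2+\|\nabla^2T\|_{1/2}+\|\Delta T\|_{1/2},\qquad \|h\|_\mY=\|T\|_{1/2} . \]

\begin{prop}
\label{prop:linear}
For large $m$, the map $\mA\colon\mX\to\mY$ is an isomorphism, and the norm of its inverse is bounded independently of $m$.
\end{prop}

\begin{proof}
For each $m$, the map $\mA$ is a compact perturbation of $\Delta-1$, and so it is Fredholm of index zero. It is therefore enough to prove that $\|h\|_\mX\leq C\|\mA h\|_\mY$.

On $\Omega$ we have $|Z_0|\leq C\sqrt N\|T\|_1$. Since $|\gamma|=\sqrt N$, Lemma~\ref{lem:restrict} shows that the finite rank terms in $\mA h$ have $\mY$-norm at most $C\|T\|_1$. Using also~\eqref{eqn:algebra}, \eqref{eqn:barrier} and the curvature bound, we find that
\[ \|\Delta T\|_{1/2}\leq\|\mA h\|_\mY+C\|T\|_2 . \]
Proposition~\ref{prop:schauder}, with $\tau$ small, now gives
\begin{equation}
\label{eqn:apriori}
\|h\|_\mX\leq C\bigl(\|\mA h\|_\mY+\|h/w\|_0\bigr) .
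\end{equation}

Suppose the estimate fails. Then, along a sequence $m\to\infty$, there are tensors $h$ with $\|h/w\|_0=1$ and $\|\mA h\|_\mY\to0$. By~\eqref{eqn:apriori} they are bounded in $\mX$.

Consider a point where $|h|=w$. If it lies outside $\Omega$, then $\mA h=L_\gamma h$ at this point, and
\[ \lp\Delta h,h\rp\leq|h|\,\Delta|h|\leq\frac{\Delta w}{w}|h|^2 . \]
By~\eqref{eqn:barrier2} this implies $|\mA h|\geq\delta w$, which is false for large $m$. So the point lies in $\Omega$.

The pairs $(H,\chi)$ are bounded in $C^2$ on compact subsets of $M$. A subsequence therefore converges locally in $C^1$ to a nonzero invariant pair $(H_\infty,\chi_\infty)$, which is bounded by $C\omega^\kappa$ and so lies in $L^2$.

We now use~\eqref{eqn:local} and the formulas of Lemma~\ref{lem:warped}. On compact sets, and up to differential operators whose coefficients are $O(m^{-1/2})$, the components of $L_\gamma h$ are $(LH,(\Delta_f+2)\chi)$. The components of $2\nabla^2\alpha(H)$ converge to $(2\nabla^2\alpha(H_\infty),0)$. Finally, $m^{-1/2}Z_0\to-\frac12\nabla\chi_\infty$. Hence the components $(2\beta_0g^B,2\sqrt m\,\beta_0)$ of $2\beta_0\gamma$ converge to
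\[ \bigl(0,-b(\nabla\chi_\infty)\bigr)=\Bigl(0,\sum_i(\chi_\infty,\Delta_f\zeta_i)\zeta_i\Bigr) . \]
Thus $\mA'H_\infty=0$ and $\mA''\chi_\infty=0$ in the sense of distributions. This contradicts Lemma~\ref{lem:zeta}.
\end{proof}

\subsection{The Nonlinear Problem}

\begin{prop}
\label{prop:nonlinear}
For large $m$, equation~\eqref{eqn:modified} has a smooth invariant solution $\tilde g=\gamma+h$ with $\|h\|_\mX\leq Cm^{-3/2}$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:error}, $\|E\|_\mY\leq Cm^{-3/2}$ and $\|E\|_{1/2}\leq Cm^{-1/2}$. By~\eqref{eqn:algebra} and~\eqref{eqn:barrier}, for $j\leq2$,
\[ \|w^{-1}\nabla^jh\|_{1/2}\leq C\|h\|_\mX,\qquad \|\nabla^jh\|_{1/2}\leq Cm^\kappa\|h\|_\mX . \]
If $m^\kappa\|h\|_\mX$ is small, then the series for $\hat h$ converges in the norm $\|\cdot\|_{1/2}$. We claim that for two such tensors,
\begin{equation}
\label{eqn:lipschitz}
\|\mathcal{Q}(h)-\mathcal{Q}(h')\|_\mY\leq C\left(m^{-1/2}+m^\kappa\|h\|_\mX+m^\kappa\|h'\|_\mX\right)\|h-h'\|_\mX .
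\end{equation}

For the first term of~\eqref{eqn:Q}, this follows from Lemma~\ref{lem:deturck} and~\eqref{eqn:algebra}. The second term is $\nabla h\ast d\alpha(H)$, with at most one additional factor of $\hat h$, and is handled in the same way. For the last two terms, note that each term of~\eqref{eqn:W} contains at most one trace. So on $\Omega$, the vector field $Z$ is $\sqrt N$ times a uniformly Lipschitz function of $h\in\mX$, and $Z-Z_0$ is $\sqrt N$ times a uniformly quadratic one. This factor and the factor $|\gamma|=\sqrt N$ are cancelled by the denominator $N-2$ in $\beta$. The claim follows.

Since $\mathcal{Q}(0)=0$ and $\kappa<\frac32$, Proposition~\ref{prop:linear} and~\eqref{eqn:lipschitz} show that
\[ h\longmapsto\mA^{-1}\bigl(2E-\mathcal{Q}(h)\bigr) \]
is a contraction of a ball of radius $Cm^{-3/2}$ in $\mX$ when $m$ is large. Its fixed point solves a quasilinear elliptic system in which the nonlocal terms $\alpha(H)$ and $\beta$ are smooth functions. It is therefore smooth.
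\end{proof}

Write this solution as $\tilde g=\tilde g^B+\tilde v^2g_{S^m}$, where $\tilde g^B=g^B+H$ and $\tilde v^2=v^2(1+m^{-1/2}\chi)$. On compact subsets of $M$, both $H$ and $\chi$ are bounded in $C^2$ by $Cm^{-3/2}$. Hence, on such sets,
\begin{equation}
\label{eqn:convergence}
\|\tilde g^B-g\|_{C^2}+\left\|m\log\frac{\tilde v}{\sqrt{N-1}}+f\right\|_{C^2}\leq\frac Cm .
\end{equation}

\subsection{Removing the Gauge}

\begin{prop}
\label{prop:gauge}
For large $m$, the metric of Proposition~\ref{prop:nonlinear} satisfies $\Ric(\tilde g)=\tilde g$.
\end{prop}

\begin{proof}
The elements of $\kk$ lift to $X_m$. By Lemma~\ref{lem:kernels} and invariance, they are Killing fields of $\tilde g$, and $b$ vanishes on them. In view of~\eqref{eqn:modified}, it is enough to show that $Z\in\kk$.

Suppose this fails along a sequence $m\to\infty$. Let $Z'=Z-Y\neq0$, where $Y\in\kk$ is chosen so that $Z'$ is orthogonal to $\kk$ in $L^2(\Omega)$. Then $\Lie_{Z'}\tilde g=\Lie_Z\tilde g$ and $b(Z')=b(Z)$, and so
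\begin{equation}
\label{eqn:soliton}
\Ric(\tilde g)=\tilde g+\tfrac12\Lie_{Z'}\tilde g+\beta\tilde g .
\end{equation}
Apply the Bianchi operator $\dv-\frac12d\tr$ of $\tilde g$. This gives
\begin{equation}
\label{eqn:Z}
\tilde\Delta Z'+\Ric(\tilde g)Z'=(N-2)\tilde\nabla\beta=\tilde\nabla b(Z') .
\end{equation}

Let $z=\tilde g(Z',Z')$. Outside $\Omega$ we have $\beta=0$ and $Z=W$, and $Yz=0$ by invariance. There~\eqref{eqn:soliton} gives $\Ric(\tilde g)(Z',Z')=z+\frac12Wz$, and so~\eqref{eqn:Z} yields
\[ \tilde g^{ab}\nabla_a\nabla_bz=\tilde\Delta z+Wz\geq-2z . \]
On the other hand, $|h|\leq Cm^{\kappa-3/2}$. By~\eqref{eqn:barrier}, we have
\[ \tilde g^{ab}\nabla_a\nabla_bw^2=\Delta w^2-\lp\hat h,\nabla^2w^2\rp\leq\left(-\frac{4\kappa}{1-2t}+C\omega^{-1/2}+C|h|\right)w^2 . \]
We may assume that $r_0$ was chosen so large that the right side is at most $-3w^2$ outside $\Omega$ for large $m$. Then $z/w^2$ attains its maximum in $\Omega$.

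Multiply $Z'$ by a constant so that this maximum is one. Equation~\eqref{eqn:Z} is linear in $Z'$, and so it still holds. By~\eqref{eqn:convergence} and Lemma~\ref{lem:warped}, it is an elliptic system on compact subsets of $M$ whose coefficients converge to those of $\mB Z'=0$. By interior estimates, a subsequence converges locally in $C^1$ to a nonzero solution of $\mB Z'=0$ with polynomial growth. This limit lies in $\kk$ by Lemma~\ref{lem:zeta}. It is also orthogonal to $\kk$ in $L^2(\Omega)$, and so it vanishes on $\Omega$. This contradicts the normalization.
\end{proof}

\subsection{Proof of the Existence Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\tilde g_m$ be the metric of Proposition~\ref{prop:gauge}, and set $g^{(m)}=\tilde g^B$ and $v_m=\tilde v/\sqrt{N-1}$. Statement (1) is the Einstein equation for this warped product.

The estimate in (2) is~\eqref{eqn:convergence}. With $\phi=-m\log v_m$, the equations~\eqref{eqn:qe} become
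\[ \Ric+\nabla^2\phi-\tfrac1m\,d\phi\otimes d\phi=g^{(m)},\qquad \Delta_\phi\phi=m\left(1-\mu e^{2\phi/m}\right) . \]
These are uniformly elliptic in harmonic coordinates, with nonlinearities which converge smoothly as $m\to\infty$. So the $C^2$ convergence improves to smooth Cheeger--Gromov convergence.

For (3), note that $\dvol_{g^B}=\rho v^{-1}\dvol_{\bar g}$. Let $s_k$ be the volume of the unit $k$-sphere, and let $J=\dvol_{\tilde g}/\dvol_\gamma$. The ratio in (3) equals
\[ \frac{s_m}{s_N(N-1)^{n/2}}\int_{\{2\bar f<N-1\}}\frac{\rho}{\sqrt{N-1}}\left(1-\frac{2\bar f}{N-1}\right)^{\frac{m-1}2}J\,\dvol_{\bar g} . \]
The factor in front tends to $(2\pi)^{-n/2}$. Moreover,
\[ |\log J|\leq C\sqrt N|h|\leq Cm^{-1}\omega^\kappa\leq Cm^{\kappa-2}\omega . \]
Hence the integrand converges pointwise to $e^{-f}\dvol_g$ and is dominated by $Ce^{-f/2}\dvol_g$. This proves (3).
\end{proof}

\subsection{Four-Manifolds and Products}

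We finish with the two results announced in the comments above.

\begin{prop}
\label{prop:four}
A four-dimensional shrinker with bounded scalar curvature has bounded curvature and satisfies $K_\infty\leq1$.
\end{prop}

\begin{proof}
The first claim is a theorem of Munteanu and Wang~\cite{MW}. The flow $g_s$ is then $\kappa$-noncollapsed in Perelman's sense~\cite{Naber}, and $|\Rm_s|\leq C(1-2s)^{-1}$.

If $x_j\to\infty$, the flows $(M,g_s,x_j)$ subconverge to an ancient flow, defined for $s<\frac12$, with the same two properties. The functions $(f-f(x_j))/|\nabla f|(x_j)$ have Hessians tending to zero, and by~\eqref{eqn:flow} the limit flow splits off a line. The three-dimensional factor has nonnegative curvature~\cite{Chen}, and it is of Type I.

By the classification of noncollapsed ancient flows in dimension three~\cite{Brendle,BDS}, this factor is flat or is a quotient of a shrinking round sphere or cylinder. Its singular time is at least $\frac12$, so $\Ric\leq g$ at $s=0$. In a basis which diagonalizes $h$, with sectional curvatures $K_{ik}\geq0$, we then have
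\[ \lp\Ro(h),h\rp=\sum_{i\neq k}K_{ik}h_{ii}h_{kk}\leq\sum_i\Ric_{ii}h_{ii}^2\leq|h|^2 . \qedhere \]
\end{proof}

\begin{cor}
\label{cor:products}
Let $M$ be as in Theorem~\ref{thm:main}, and let $M_1,\dotsc,M_j$ be compact shrinkers, each of which is nondegenerate or Einstein. Then $M_1\times\dotsb\times M_j\times M$ is a smooth pointed limit of compact quasi-Einstein SMMS with $m\to\infty$.
\end{cor}

\begin{proof}
The manifold $X_m$ is closed and Einstein of dimension $N$. Apply Theorem~\ref{thm:main} to $M_j$ with $N$ in place of $m$; if $M_j$ is Einstein, take a constant warping function instead. We obtain a closed quasi-Einstein SMMS $(M_j,g',(v')^N\dvol)$ whose characteristic constant $\mu'$ tends to one.

The metric $g'+(v')^2\tilde g_m/\mu'$ on $M_j\times X_m$ is Einstein and $\mathrm{O}(m+1)$-invariant. Its orbit space has warping function $v'v_m$, up to a constant factor, and converges to the product shrinker $M_j\times M$. Now repeat this step for the remaining factors.
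\end{proof}

Such products are usually degenerate. For example, if $M_1$ is Einstein and $f$ is nonconstant on $M$, then $\psi\Ric_{M_1}$ is an infinitesimal deformation of $M_1\times M$ by~\eqref{eqn:ids1}.

\appendix
\section{Two Computations}

\subsection{The First Order Term}

\begin{lem}
\label{lem:first_order}
In the notation of Section~\ref{sec:approx}, the derivative of $S$ with respect to $\eps$ at $\eps=0$ is $\mK_0-\Ric+\Ric^2$.
\end{lem}

\begin{proof}
At a shrinker, the variation of $\Ric+\nabla^2f-g$ in the direction $(\dot g,\dot f)$ is
\[ -\tfrac12L\dot g+\tfrac12\Lie_\xi g,\qquad \xi=\dv_f\dot g-\tfrac12\nabla\tr\dot g+\nabla\dot f . \]
Since $t=\frac\eps2\psi$, we have $\dot g=-\psi\Ric$ and $\dot f=-\frac12\psi R$. By~\eqref{eqn:ids1}, $L\dot g=-2\nabla_V\Ric$ and $\xi=-\frac12\nabla R$. So the derivative of $S$ is $\nabla_V\Ric-\frac12\nabla^2R$.

On the other hand, the Ricci identity gives, for any function $f$ with gradient $V$,
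\[ \Rm(V,\cdot,V,\cdot)=\tfrac12\nabla^2|\nabla f|^2-\nabla_V\nabla^2f-(\nabla^2f)^2 . \]
Substituting~\eqref{eqn:shrinker}, we obtain $\mK_0=\nabla_V\Ric-\frac12\nabla^2R+\Ric-\Ric^2$.
\end{proof}

\subsection{Invariant Tensors on a Warped Product}

\begin{lem}
\label{lem:warped}
Let $\gamma=g+v^2g_{S^m}$ and $h=H+\phi\,v^2g_{S^m}$, and abbreviate the latter as $h=[H,\phi]$. Put $\eta=d\log v$ and $\xi=H(\eta)-\phi\eta$. For a function $u$ and a vector field $Z$ on the base, and with the right sides computed using $g$,
\begin{align*}
\Delta h&=\bigl[\Delta H+m\nabla_\eta H-m(\eta\otimes\xi+\xi\otimes\eta),\ \Delta\phi+m\lp\eta,d\phi\rp+2\lp\xi,\eta\rp\bigr],\\
\Ro(h)&=\Bigl[\Ro(H)-\frac{m\phi}{v}\nabla^2v,\ \frac{(m-1)(1-|dv|^2)}{v^2}\phi-\frac{\lp\nabla^2v,H\rp}{v}\Bigr],\\
\dv h-\tfrac12d\tr h&=\dv H+m\xi-\tfrac12d(\tr H+m\phi),\\
\nabla^2u&=\bigl[\nabla^2u,\ \lp\eta,du\rp\bigr],\\
\Delta Z+\Ric(Z)&=\Delta Z+m\nabla_\eta Z+\Ric(Z)-m\nabla_Z\eta-2m\,\eta(Z)\eta .
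\end{align*}
\end{lem}

\begin{proof}
For a unit vertical vector $e$ and a horizontal field $Z$, we have $\nabla_eZ=\eta(Z)e$, and the horizontal part of $\nabla_ee$ is $-\eta$. Hence $(\nabla_eh)(e,\cdot)=\xi$ and
\[ |\nabla h|^2=|\nabla H|^2+m|d\phi|^2+2m|\xi|^2 . \]
The first formula is the Euler--Lagrange expression of this quantity for the measure $v^m\dvol$. The others follow from the same identities and from the curvature of a warped product. The sectional curvature of a vertical plane is $v^{-2}(1-|dv|^2)$, and the mixed curvatures are given by $-v^{-1}\nabla^2v$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALL} V.~Apostolov, A.~Lahdili and E.~Legendre, \emph{From K\"ahler Ricci solitons to Calabi--Yau K\"ahler cones}, preprint, 2024.

\bibitem{BCCD} R.~H. Bamler, C.~Cifarelli, R.~J. Conlon and A.~Deruelle, \emph{A new complete two-dimensional shrinking gradient K\"ahler--Ricci soliton}, Geom. Funct. Anal. \textbf{34} (2024).

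\bibitem{BHM} W.~Batat, S.~J. Hall and T.~Murphy, \emph{Destabilising compact warped product Einstein manifolds}, arXiv:1607.05766.

\bibitem{Brendle} S.~Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. \textbf{225} (2020).

\bibitem{BDS} S.~Brendle, P.~Daskalopoulos and N.~Sesum, \emph{Uniqueness of compact ancient solutions to three-dimensional Ricci flow}, Invent. Math. \textbf{226} (2021).

\bibitem{CDP} P.~Cannarsa and G.~Da Prato, \emph{Infinite-dimensional elliptic equations with H\"older-continuous coefficients}, Adv. Differential Equations \textbf{1} (1996).

\bibitem{CaoZhou} H.-D. Cao and D.~Zhou, \emph{On complete gradient shrinking Ricci solitons}, J. Differential Geom. \textbf{85} (2010).

\bibitem{CaoZhu} H.-D. Cao and M.~Zhu, \emph{Linear stability of compact shrinking Ricci solitons}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

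\bibitem{Case} J.~S. Case, \emph{The energy of a smooth metric measure space and applications}, arXiv preprint, November 2010.

\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009).

\bibitem{CM} T.~H. Colding and W.~P. Minicozzi II, \emph{Singularities of Ricci flow and diffeomorphisms}, Publ. Math. Inst. Hautes \'Etudes Sci. (2025).

\bibitem{Hall} S.~J. Hall, \emph{Quasi-Einstein metrics on hypersurface families}, J. Geom. Phys. \textbf{64} (2013).

\bibitem{HPW} C.~He, P.~Petersen and W.~Wylie, \emph{On the classification of warped product Einstein metrics}, Comm. Anal. Geom. \textbf{20} (2012).

\bibitem{KO} D.~Kim and T.~Ozuch, \emph{Blowdowns along Ricci flow in dimension four}, arXiv:2611.00139.

\bibitem{Kroencke} K.~Kr\"oncke, \emph{Rigidity and infinitesimal deformability of Ricci solitons}, arXiv:1408.6751.

\bibitem{LPP} H.~L\"u, D.~N. Page and C.~N. Pope, \emph{New inhomogeneous Einstein metrics on sphere bundles over Einstein--K\"ahler manifolds}, Phys. Lett. B \textbf{593} (2004).

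\bibitem{Lunardi} A.~Lunardi, \emph{Schauder theorems for linear elliptic and parabolic problems with unbounded coefficients in $\bR^n$}, Studia Math. \textbf{128} (1998).

\bibitem{MW} O.~Munteanu and J.~Wang, \emph{Geometry of shrinking Ricci solitons}, Compos. Math. \textbf{151} (2015).

\bibitem{Naber} A.~Naber, \emph{Noncompact shrinking four solitons with nonnegative curvature}, J. Reine Angew. Math. \textbf{645} (2010).

\bibitem{NO} K.~Naff and T.~Ozuch, \emph{Linear stability of the blowdown Ricci shrinker in 4D}, arXiv:2509.05470.

\bibitem{Perelman} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989).

\end{thebibliography}

\end{document}
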